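\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\Ch}{\mathsf{C}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\Conf}{\mathrm{Conf}}
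\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\len}{\mathrm{length}}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The optimal uniform stable range]{The optimal uniform stable range for local systems on spaces of smooth hypersurface sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a smooth complex projective variety of dimension $n\geq 3$, and let $\delta$ be the least degree of a curve on $Y$. The space of smooth degree $d$ hypersurface sections of $Y$ carries irreducible symplectic or orthogonal local systems built from vanishing cohomology. Howe showed that the Hodge Euler characteristic of each of them stabilizes as $d$ grows. We show that the Betti numbers are stable in degrees below $(n-1)\delta d-O(1)$, for all of these local systems at once. This slope is optimal whenever the curves of degree $\delta$ are smooth. For $Y=\PP^n$ and large $d$, the first unstable degree is exactly $(n-1)(d-2)-2$.
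\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Howe \cite{Howe} proved a motivic form of representation stability for spaces of smooth hypersurface sections. His theorem concerns Euler characteristics and treats one representation at a time. Here we prove stability for the individual Betti numbers in a range that does not depend on the representation, and we determine the best such range.

\subsection{Cohomological stabilization}
Let $Y$ be a connected smooth complex projective variety of dimension $n$ with a very ample line bundle $\Lc$. Let $U_d\subset W_d=H^0(Y,\Lc^d)$ be the set of sections $f$ whose zero scheme $X_f$ is a smooth hypersurface. The \emph{vanishing cohomology}
\[ V=\ker\big(H^{n-1}(X_f,\QQ)\to H^{n+1}(Y,\QQ)\big) \]
forms a local system $\Vc$ on $U_d$. Its monodromy lies in the symplectic or orthogonal group $G$ of the intersection form. For a partition $\sigma$, let $V_\sigma\subset V^{\otimes|\sigma|}$ be the traceless part of the Schur functor attached to $\sigma$, and let $\Vc_\sigma$ be the corresponding local system. Each $V_\sigma$ is zero or irreducible, and every irreducible algebraic representation of $G$ arises in this way.

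Theorem A of \cite{Howe} says that, for fixed $\sigma$, the class
\begin{equation}\label{eq:howe}
\chi_{\mathrm{HS}}\big(H_c^\bullet(U_d,\Vc_\sigma)\big)\big/[\QQ(-\dim U_d)]
\end{equation}
converges in the completed Grothendieck ring of Hodge structures as $d\to\infty$. Write $\delta$ for the least $\Lc$-degree of a curve on $Y$.

\begin{maintheorem}\label{thm:A}
Let $n\geq3$. There are a constant $c$ and integers $b_i(\sigma)$, depending only on $(Y,\Lc)$, such that
\begin{equation}\label{eq:stable}
\dim H^i(U_d,\Vc_\sigma)=b_i(\sigma)
\end{equation}
for all $d$, all partitions $\sigma$, and all $i<(n-1)\delta d-c$. Moreover $b_i(\sigma)=0$ if $|\sigma|>2i$.
\end{maintheorem}

No bound is placed on $\sigma$ in terms of $d$. In particular, in each degree of this range only finitely many irreducible representations of $G$ have any cohomology.

Let $\iota(d)$ be the least $i$ such that \eqref{eq:stable} fails for some $\sigma$.

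\begin{maintheorem}\label{thm:B}
Let $n\geq 3$.
\begin{enumerate}
\item If every curve of degree $\delta$ on $Y$ is smooth, for instance if $Y$ contains a line, then $\iota(d)=(n-1)\delta d+O(1)$ as $d\to\infty$.
\item If $(Y,\Lc)=(\PP^n,\Oc(1))$, then for all sufficiently large $d$,
\[ \iota(d)=(n-1)(d-2)-2. \]
\end{enumerate}
\end{maintheorem}

We also obtain a uniform version of Howe's theorem. We give $\Vc_\sigma$ its natural weight $(n-1)|\sigma|$.

\begin{maincorollary}\label{cor:C}
Let $n\geq3$. There is a constant $c$ such that, for all $d$ and all $\sigma$, the class \eqref{eq:howe} differs from its limit by a class of weights at most $(n-1)|\sigma|-(n-1)\delta d+c$.
\end{maincorollary}

\begin{example}
For $\PP^n$ the first unstable class has coefficients in $\Vc^{\otimes(d+2)}$. It comes from the linear relation among the values of a form of degree $d$ at $d+2$ collinear points. Although cubic surfaces lie outside the scope of Theorem \ref{thm:B}, the formula there gives degree $0$ and the fifth tensor power. This matches the quintic invariant of the Weyl group of $E_6$.
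\end{example}

\begin{remark}
We do not treat $n\leq2$, and we do not prove optimality when some curve of degree $\delta$ is singular. The constant $c$ and the threshold for $d$ in Theorem \ref{thm:B}(2) are not made explicit. Hodge structures are compared only through their Euler characteristics.
\end{remark}

\subsection{The method}
For $|\sigma|=O(d)$ we compare algebraic and continuous sections by inclusion--exclusion. Since $\Vc^{\otimes k}$ is computed from $k$ marked points of $Y$, the comparison holds until too many marked points lie on a curve.

For larger $\sigma$ we use a different argument. The action of the Lie algebra $\gf\subset V^{\otimes2}$, iterated $q$ times, sends a class $u\in H^i(U_d,\Vc_\sigma)$ to a class $\rho(u)$ with coefficients in $\Vc^{\otimes2q}\otimes\Vc_\sigma$. Here $q=O(d)$ does not depend on $\sigma$. A Lefschetz argument, valid for any local system, lets us test $\rho(u)$ near hypersurfaces with $q$ prescribed singular points, with most pairs of marked points placed at these singular points. There the local monodromy groups force $\rho(u)$ to vanish.

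\subsection{Related work}
For constant coefficients, motivic stabilization is due to Vakil and Wood \cite{VW}. Cohomological stabilization is due to Tommasi \cite{Tommasi} for $\PP^n$, and to Aumonier \cite{Aum1} and Das and Howe \cite{DH} in general. Banerjee \cite{Banerjee} treated $\Vc$ on $\PP^n$. The closest earlier result is that of Aumonier and Das \cite{AD}, who compare hypersurfaces with $r$ distinct marked points to a space of continuous sections in degrees $i$ with $d>2i+2r+3$. Aumonier \cite{Aum2} extends this to spaces of maps out of hypersurfaces and announces computations for Schur functors. Section \ref{sec:small} follows these papers in using continuous sections of the jet bundle, and its inclusion--exclusion is a form of Vassiliev's method \cite{Vassiliev,DH}.

Stable ranges independent of the representation were obtained for mapping class groups, braid groups and other families of groups by Miller, Patzt, Petersen and Randal-Williams \cite{MPPR}. They use stabilization maps and Borel's vanishing theorem, and they do not expect their slopes to be optimal. The idea of killing low-degree classes by a long product of operators is akin to Gaifullin's treatment of transvections acting on the homology of Torelli groups \cite{Gaifullin}.

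\subsection{Outline}
Section \ref{sec:rep} collects representation theory, and Section \ref{sec:interp} contains interpolation estimates. Sections \ref{sec:small} and \ref{sec:large} treat small and large partitions. The proofs of the main results are completed in Subsection \ref{ss:end}.

\subsection{Notation}
From now on $n\geq3$. We write $W=W_d$, $U=U_d$ and $N=\dim W$. We fix a constant $A$, to be chosen in terms of $n$ and $\delta$. Implied constants depend only on $(Y,\Lc)$ and $A$, and $d$ is large in terms of these. We put
\[ D=n\delta d,\qquad I=(n-1)\delta d-c \]
for a sufficiently large integer constant $c$, except that \emph{for $(\PP^n,\Oc(1))$ we put $I=(n-1)(d-2)-2$}. We write $\Conf_r\subset Y^r$ for the space of distinct ordered points. For $\bz\in\Conf_r$, the union of the first-order neighborhoods of its points is $2\bz$, and $W_\bz\subset W$ is the space of sections vanishing on $2\bz$. The scheme $\Sing(f)$ is defined by the ideal $\Jc_f$ generated by $f$ and its first derivatives. Coefficients are rational, and are extended to $\CC$ when convenient.

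\section{Some representation theory}\label{sec:rep}

\subsection{Traceless tensors}
We use the following classical facts \cite[Chapter 10]{GW}. The traceless part $V^{[k]}$ of $V^{\otimes k}$ is a sum of copies of the $V_\sigma$ with $|\sigma|=k$, and its complement involves only smaller partitions. Hence every constituent of $V^{\otimes k}\otimes V_\sigma$ has size at least $|\sigma|-k$. If $\dim V\geq 2k$, a Schur functor of degree $k$ is the sum of $V_\sigma$ and smaller constituents whose multiplicities do not depend on $\dim V$. In that case also
\begin{equation}\label{eq:brauer}
V^{\otimes k}=\bigoplus_{u\equiv k\ (2)}(V^{[u]})^{\oplus m_u(k)},\qquad m_u(k)=\binom ku(k-u-1)!!.
\end{equation}
This applies whenever $k=O(d)$, since $\dim V$ grows like $d^n$.

The highest weight $\lambda$ of $V_\sigma$ is $\sigma$, unless $G$ is orthogonal and $\sigma$ has more than $\frac12\dim V$ rows. In that case $V_\sigma=V_\lambda\otimes\det$. For large $d$ the monodromy is Zariski dense in $G$ (\cite[\S4.4]{Deligne}; see \cite[\S4]{Howe}), so the nonzero $\Vc_\sigma$ are irreducible and pairwise non-isomorphic.

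Regard $\gf=\mathrm{Lie}\,G$ as $\Sym^2V$ or $\bigwedge^2V$, with dual bases $X_\alpha$ and $X^\alpha$. For a representation $M$ of $G$ and $q\geq1$, define the $G$-map
\[ \rho\colon M\to V^{\otimes2q}\otimes M,\qquad \rho(w)=\sum X^{\alpha_1}\otimes\dots\otimes X^{\alpha_q}\otimes X_{\alpha_1}\cdots X_{\alpha_q}w. \]

\begin{lemma}\label{lem:rho}\hfill
\begin{enumerate}
\item If $M$ is irreducible of highest weight $\lambda$ and $|\lambda|\geq2q$, then the projection of $\rho$ to $V^{[2q]}\otimes M$ is injective.
\item Let $S\subset\{1,\dots,q\}$ omit at most $p$ elements, and let $F_j\subset V$, for $j\in S$, be mutually orthogonal nondegenerate subspaces of dimension at least $3$. Compose $\rho$ with the projection of the $j$th pair of factors to $F_j^{\otimes2}$ for each $j\in S$, and let $M_S$ be the image. Then at least $q-3p$ factors of $\prod_{j\in S}\gf(F_j)$ act nontrivially on each irreducible constituent of $M_S$.
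\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $F$ be a maximal isotropic subspace and let $X\in\gf\cap F^{\otimes2}$ have maximal rank. It lies in an $\mathfrak{sl}_2$-triple whose semisimple element is $(1,\dots,1)$ or $(1,\dots,1,0)$. The value of $\lambda$ on this element is at least $|\lambda|/2\geq q$, so $X^q\neq0$ on $M$. The tensor $X^{\otimes q}$ is traceless, and pairing it with $\rho(w)$ gives $X^qw$. So the projection is nonzero, hence injective.

(2) The coordinates of the composite are spanned by the maps $w\mapsto X_1\cdots X_qw$ with $X_j\in\gf(F_j)$ for $j\in S$. For $j\notin S$ we may take $X_j$ to be a product of two vectors, each lying in some $F_{j'}$ or orthogonal to all of them. Such an $X_j$ commutes with all but two of the $\gf(F_{j'})$. If $w$ is killed by more than $2p$ of these algebras, then some $X_{j'}$ kills $w$ and commutes with all the other factors. So $w$ maps to zero.
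\end{proof}

\subsection{A singularity with large monodromy}\label{ss:g}
Fix $g=t_1^{e_1}+\dots+t_n^{e_n}$ with pairwise coprime exponents $e_a\geq4$, and fix $\nu\geq\max e_a$ such that $g$ is determined by its $\nu$-jet. The Milnor monodromy of $g$ does not have the eigenvalue $1$, so the intersection form on the middle cohomology $F$ of the Milnor fiber is nondegenerate. The vanishing cycles span $F$ and form one orbit, and the monodromy group is infinite because $g$ is not simple \cite[Chapter 3]{AGV}. By the lemmas of \cite[\S4.4]{Deligne}, the monodromy group of the miniversal deformation of $g$ is therefore Zariski dense in $\mathrm{Sp}(F)$ or $\mathrm{O}(F)$.

\section{Interpolation}\label{sec:interp}

\subsection{Dependent schemes}
A \emph{relation} on a finite subscheme $E\subset Y$ is a linear form on $H^0(E,\Lc^d)$ that kills $W$. We call $E$ \emph{dependent} if it has a nonzero relation. A \emph{bounded curve} is a reduced curve in $Y$ of degree $O(1)$. Such curves form a bounded family. Thus they depend on $O(1)$ parameters, their genera and numbers of singular points are $O(1)$, their ideals are generated in degree $O(1)$, and Serre vanishing holds uniformly for them. In particular, being singular along a bounded curve $\Gamma$ imposes $nd\deg\Gamma-O(1)$ conditions on $W$.

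\begin{lemma}\label{lem:curve}
Let $E$ be dependent of length $O(d)$. There is a bounded curve $\Gamma$ such that every relation on $E$ is supported at points of $\Gamma$, and
\[ \len(E\cap\Gamma_i)\geq d\deg\Gamma_i-O(1) \]
for each component $\Gamma_i$ of $\Gamma$.
\end{lemma}

We call $\Gamma$ a \emph{special curve} of $E$. If $E$ is independent, its special curve is empty.

\begin{proof}
Embed $Y$ in projective space by $\Lc$, and let $\Delta h$ be the first difference of the Hilbert function of $E$. Its sum is $O(d)$, so $\Delta h(t)=O(1)$ for some $t\in[d/3,2d/3]$. By Macaulay's theorem $\Delta h$ does not increase after that. Increasing $t$ by $O(1)$, we get $\Delta h(t)=\Delta h(t+1)=s\leq t$, where $s=O(1)$, and $s>0$ because $E$ is dependent. In this situation the forms of degree at most $t$ vanishing on $E$ generate the saturated, $t$-regular ideal of a one-dimensional scheme $Z$ of degree $s$ \cite{BGM,AM}. We have $Z\subset Y$, and by regularity the space of relations is dual to $H^1(Z,\Ic_{E/Z}(d))$.

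Let $\Gamma'$ be a one-dimensional component of $Z_{\mathrm{red}}$, and let $\Gamma''$ be the union of the other such components. The sheaf $\Ic_{\Gamma''}^s/\Ic_{\Gamma''}^s\Ic_{\Gamma'}^s$ is filtered by quotients of sums of copies of $\Oc_{\Gamma'}(-c_1)$, with $c_1=O(1)$. Call $\Gamma'$ \emph{light} if
\[ \len(E\cap\Gamma')\leq(d-c_1)\deg\Gamma'-2p_a(\Gamma'). \]
On sheaves with support of dimension at most one, $H^1$ is right exact and is unchanged by kernels of finite length. So for light $\Gamma'$ we have $H^1(\Ic_E\otimes\Oc_{\Gamma'}(d-c_1))=0$, and hence
\begin{equation}\label{eq:light}
H^1\big(\Ic_E\otimes(\Ic_{\Gamma''}^s/\Ic_{\Gamma''}^s\Ic_{\Gamma'}^s)(d)\big)=0.
\end{equation}

Let $\Gamma$ be the union of the components that are not light, let $Z_1$ be the purely one-dimensional part of $Z$ supported on $\Gamma$, and put $\Nc=\ker(\Ic_{E/Z}\to\Oc_{Z_1})$. The sum of the sheaves in \eqref{eq:light} maps, with finite cokernel, to the quotient of $\Nc(d)$ by its largest subsheaf of finite length. Therefore $H^1(\Nc(d))=0$, and every relation factors through $H^0(E\cap Z_1,\Lc^d)$.
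\end{proof}

\subsection{Versal sections}
The next lemma is Teissier's idealistic Bertini theorem \cite{Teissier}.

\begin{lemma}\label{lem:bertini}
Let $f$ be a general point of an irreducible subvariety $T\subset W$. The tangent space to $T$ at $f$ consists of sections of the integral closure of $\Jc_f$. Hence this ideal imposes at most $\operatorname{codim}T$ conditions on $W$.
\end{lemma}

\begin{proof}
Let $F(x,t)$ be the universal equation on $Y\times T$, and take the normalized blow-up of $(F,\partial_xF)$. After shrinking $T$, each exceptional divisor is generically smooth over $T$. Near its general point, a vector field $\partial_t$ therefore lifts to a field $\zeta$ tangent to the divisor. Then $\zeta F=\partial_tF+\sum\zeta(x_a)\partial_{x_a}F$ vanishes along the divisor to at least the order of $F$. So $\partial_tF$ is integral over $(F,\partial_xF)$.
\end{proof}

We call $f$ \emph{versal} if $\Sing(f)$ is finite and independent. A neighborhood of a versal $f$ in $W$ is the product of a ball and the bases of the miniversal deformations of the singular points of $X_f$.

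Choose $q\leq Ad$ very general points $x_1,\dots,x_q$, with local coordinates at each. Let $\Lambda\subset W$ be the space of $f$ whose $\nu$-jet at each $x_j$ is a multiple $\lambda_j(f)g$ of $g$.

\begin{proposition}\label{prop:versal}
The $\nu$-jets at the $x_j$ are independent, and the non-versal elements of $\Lambda$ have codimension at least $I$. Consequently there is a subspace $\Pi\subset\Lambda$ of dimension $I$ such that each nonzero $f\in\Pi$ is versal and has $\lambda_j(f)=0$ for fewer than $D$ indices $j$.
\end{proposition}

\begin{proof}
A bounded curve $\Gamma$ contains $O(1)$ of the $x_j$. By Lemma \ref{lem:curve} the jets are therefore independent, even in degree $d-O(1)$. Multiplying by sections of $\Ic_\Gamma^3$ of bounded degree, we can prescribe the jets at the $x_j\notin\Gamma$ without changing a section modulo $\Ic_\Gamma^3$. Hence
\begin{equation}\label{eq:coker}
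\Lambda\to H^0(\Lc^d\otimes\Oc_Y/\Ic_\Gamma^3)\quad\text{has cokernel of dimension }O(1).
\end{equation}

Let $f$ be a general point of a component of the non-versal locus of codimension at most $D$ in $\Lambda$. By Lemma \ref{lem:bertini}, $\overline{\Jc_f}$ imposes $e=O(d)$ conditions on $W$. If its colength exceeds $e$, its zero scheme contains a dependent subscheme of length $e+1$. Otherwise Lech's inequality \cite{Lech}, which bounds the multiplicity of an ideal by $n!$ times its colength, gives $\len\,\Sing(f)\leq n!\,e$. In both cases $\Sing(f)$ contains a dependent subscheme $E$ of length $O(d)$.

Let $\Gamma$ be a special curve of $E$. On the normalization of each $\Gamma_i$, the $1$-jet $j^1f$ vanishes on a divisor of degree $d\deg\Gamma_i-O(1)$. Given these divisors, $j^1f|_\Gamma$ lies in a space of dimension $O(1)$. So $j^1f|_\Gamma$ depends on at most $d\deg\Gamma+O(1)$ parameters. By \eqref{eq:coker}, the map $f\mapsto j^1f|_\Gamma$ has rank $nd\deg\Gamma-O(1)$ on $\Lambda$. The codimension of our component is thus at least
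\begin{equation}\label{eq:codim}
(n-1)d\deg\Gamma-O(1).
\end{equation}

This suffices unless $(Y,\Lc)=(\PP^n,\Oc(1))$. In that case we may assume that $\Gamma$ is a line along which $f$ is not singular. Then $\Sing(f)\cap\Gamma$ is a divisor $\Delta$ of degree at most $d-1$, so it is independent. A nonzero relation on $E$ is therefore not killed by every linear form vanishing on $\Gamma$. Multiplying it by a suitable one gives a nonzero relation in degree $d-1$, supported at the points of $\Delta$ that are not nodes of $X_f$. Apply Lemma \ref{lem:curve} to the part of $E$ at these points. If its special curve has a component other than $\Gamma$, then \eqref{eq:codim} applies to a curve of degree at least $2$ and we are done. Otherwise only $O(1)$ points of $\Delta$ are nodes.

Let $p$ be the number of simple points of $\Delta$. Then $j^1f|_\Gamma$ depends on at most $(d+p)/2+O(1)$ parameters. At a simple point, the row of the Hessian in the direction of $\Gamma$ is nonzero and is determined by $j^1f|_\Gamma$. The Hessian determinant is thus a nonzero polynomial in the complementary block. These blocks can be varied independently by sections of $\Ic_\Gamma^2$, so by \eqref{eq:coker} the degeneracy of the Hessians imposes $p-O(1)$ further conditions. The codimension is at least $nd-(d+p)/2+p-O(1)>I$.

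Finally, the $\lambda_j$ are linearly independent, so a general $\Pi$ has the stated properties.
\end{proof}

\section{Small partitions}\label{sec:small}

In this section $k\leq Ad$ and $R=(n+1)k+D$. We write (Sm) for the hypothesis that all curves of degree $\delta$ on $Y$ are smooth.

\subsection{A topological model}
Let $J^1$ be the bundle of $1$-jets of $\Lc^d$, and write $s_0$ for the image in $\Lc^d$ of a section $s$ of $J^1$. Let $W'\supset W$ be a finite-dimensional real vector space of continuous semialgebraic sections of $J^1$. We take it so large that its elements assume arbitrary values at any $R+k+1$ points. The union of these spaces is dense in the space of continuous sections. Let $U'\subset W'$ be the set of nowhere vanishing sections, so that $U=U'\cap W$.

For a constructible complex $\Gc$ on an oriented manifold $T$, put $\Ch(T,\Gc)=R\Gamma_c(T,\Gc)[\dim_\RR T]$, with homology $H_i(T,\Gc)$. Gysin maps make this covariant for embeddings of manifolds.

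Let $\Xc$ be the direct image on $W'$ of the constant sheaf on $\{(s,y):s_0(y)=0\}$. Restriction and the Thom class give maps $H^*(Y)\to\Xc\to H^*(Y)[2]$ whose composite is multiplication by $\eta=c_1(\Lc^d)$. Write $H^*(Y)=P\oplus\eta H^*(Y)$ with $P$ the primitive cohomology. Define $\Kc[1-n]$ and $\Vc[1-n]$ as the fibers of $\Xc\to H^*(Y)[2]$ and $\Xc\to\eta H^*(Y)[2]$ respectively. By the Lefschetz theorems, this $\Vc$ restricts to the vanishing cohomology on $U$. There are a splitting and a triangle
\begin{equation}\label{eq:split}
\Xc\cong\eta H^*(Y)[2]\oplus\Vc[1-n],\qquad \Kc\to\Vc\to P[n+1].
\end{equation}
Note that $P[n+1]$ lies in homological degrees at least $1$.

Let $\hat Y$ be the total space of $\Lc^{-d}$ minus the zero section. Then $\Kc^{\otimes k}$ is the compactly supported direct image of $\QQ[(n+1)k]$ from
\begin{equation}\label{eq:half}
\big\{(s,\bv)\in W'\times\hat Y^k:\ \mathrm{Re}\textstyle\sum_lv_l(s_0)\geq0\big\}.
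\end{equation}
Indeed, a closed half-space has no compactly supported cohomology. So if the $v_l$ are allowed to vanish we obtain $\Xc[n-1]^{\otimes k}$, and removing the zero sections gives $\Kc^{\otimes k}$.

\subsection{Dimension counts}
Fix $c_0$ such that $\Jc_f(d+c_0)$ is globally generated for all $d$ and $f$. Call $\bz\in\Conf_r$ \emph{tame} if every integral curve $\Gamma$ contains at most $(d+c_0)\deg\Gamma$ of its points. If $\Sing(f)$ is finite, then every configuration in it is tame.

To $(\bz,\by)\in\Conf_r\times Y^k$ attach the scheme $E=2\bz\cup\{y_1,\dots,y_k\}$. Let $\Sigma$ be a stratum of a sufficiently fine stratification of $\Conf_r\times Y^k$. Let $\Xi(\Sigma)$ be the set of $(\bz,\bv,f)$ over $\Sigma$ such that $f\in W_\bz$ and $\sum v_l$ kills $W_\bz$. Define
\[ \cost(\Sigma)=2N+(n+1)k-r-2\dim\Xi(\Sigma). \]
Let $\Theta_k\subset\hat Y^k$ be the locus where $\sum v_l=0$ in $W^*$. Let $\Theta_k^\circ$ be its open subset where the $v_l$ do not already cancel over each point of $Y$, and put
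\[ I_0=\min_{k\leq\delta d+2}\big((n+1)k-2\dim\Theta_k^\circ\big). \]
Since $\delta d+2$ general points on a curve of degree $\delta$ have a relation with nonzero coefficients, $I_0\leq(n-1)\delta d+O(1)$. For $\PP^n$, a dependent set of at most $d+2$ points consists of $d+2$ collinear points. So $\dim\Theta^\circ_{d+2}=2(n-1)+d+3$, and $I_0=(n-1)(d-2)-2=I$.

\begin{lemma}\label{lem:cost}
Let $r,k=O(d)$, and consider only tame $\bz$.
\begin{enumerate}
\item Every cost is nonnegative. If $E$ is dependent, the cost is at least $(n-1)\delta d-O(1)$.
\item If \textup{(Sm)} holds and $E$ is dependent, the cost is at least $I_0$, and it exceeds $I_0$ if $r>0$.
\item The pairs $(\bz,f)$ with $f\in W_\bz$ form a set of dimension at most $N-r$. Those with $r'$ points of $\bz$ on a bounded curve form a set of dimension at most $N-r-(n-2)r'+O(1)$.
\item For any $p=O(d)$, the stalks of $\Kc|_W$ vanish in positive degrees outside a set of codimension at least $p$.
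\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $t=\dim\Sigma$, and let $h$ be the number of conditions imposed by $E$. Then $\dim\Xi(\Sigma)\leq t+k+N-h$, so
\[ \cost(\Sigma)\geq(n-1)k-r+2(h-t). \]
Let $\Gamma$ be a special curve of $E$. The points off $\Gamma$ contribute their full length to $h$, and at most $n$ each to $t$. Suppose such a point equals $b$ of the $y_l$. Its contribution to the right side is at least
\begin{equation}\label{eq:local}
(n-1)b+1\ \text{ if it lies in }\bz,\qquad(n-1)(b-2)\ \text{ otherwise.}
\end{equation}
In the second case $b\geq2$, or else $\Xi(\Sigma)$ is empty.

Suppose $\Gamma$ contains $r_\Gamma$ points of $\bz$ and $a$ other points of $E$. Let these move in dimension $t_\Gamma\leq a+r_\Gamma+O(1)$, and let the part of $E$ at these points impose $h_\Gamma$ conditions. Then
\begin{equation}\label{eq:cost}
\cost(\Sigma)\geq(r-r_\Gamma)+(n-1)a-r_\Gamma+2(h_\Gamma-t_\Gamma).
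\end{equation}
With the same notation for each component, $a_i+2r_i\geq d\deg\Gamma_i-O(1)$. Restrict sections first to $\Gamma$ and then to $\Ic_\Gamma/\Ic_\Gamma^2$. By tameness,
\begin{equation}\label{eq:rank}
h_\Gamma\geq\textstyle\sum_i\big(d\deg\Gamma_i+(n-1)r_i\big)-O(1).
\end{equation}
Substituting in \eqref{eq:cost} and using $n\geq3$, we get
\begin{equation}\label{eq:cost2}
\begin{split}
\cost(\Sigma)&\geq r+(n-3)(a+2r_\Gamma)+2d\deg\Gamma-O(1)\\
&\geq r+(n-1)d\deg\Gamma-O(1).
\end{split}
\end{equation}

(2) Suppose the cost is at most $I_0$. By \eqref{eq:cost2}, $r=O(1)$ and $\Gamma$ has degree $\delta$, so $\Gamma$ is smooth, say of genus $\gamma$. The divisor $\Delta=E\cap\Gamma$ is dependent, and $h_\Gamma=h_\Delta+(n-1)r_\Gamma$, where $h_\Delta$ is the number of conditions it imposes. Dropping a simple point of $\Delta$ does not increase the right side of \eqref{eq:cost}. So we may assume $\deg\Delta\leq\delta d+2$, with $\Delta$ still dependent.

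Let the pairs $(\Gamma,\Oc_\Gamma(\Delta))$ move in dimension $e$, so that $t_\Gamma\leq e+a+r_\Gamma-\gamma$. The general members of the systems $|\Delta|$ are reduced, impose $h_\Delta$ conditions, and move in dimension $e+a+2r_\Gamma-\gamma$. Their relations are given by evaluating sections of $\omega_\Gamma\otimes\Lc^{-d}(\Delta)$, so they have relations with all coefficients nonzero. Therefore
\[ I_0\leq(n-1)(a+2r_\Gamma)+2h_\Delta-2(t_\Gamma+r_\Gamma)\leq\cost(\Sigma)-r. \]

(3) Take $k=0$. The dimension in question is $N-(h-t)$. A point off $\Gamma$ contributes at least $1$ to $h-t$, and at least $n$ if it is confined to a given curve. By \eqref{eq:rank}, the component $\Gamma_i$ contributes at least $d\deg\Gamma_i+(n-2)r_i-O(1)$. This is at least $r_i$, and also at least $(n-1)r_i-O(1)$.

(4) By \eqref{eq:half}, $\Kc^{\otimes p}|_W$ is the Fourier--Sato transform of $R\alpha_!\QQ[(n+1)p]$, where $\alpha\colon\hat Y^p\to W^*$ is addition. By (1), $\dim\Theta_{2p}\leq(n+1)p$. This says that $\alpha$ is semismall, so $R\alpha_!\QQ[(n+1)p]\in{}^pD^{\leq0}$. The transform shifted by $N$ is exact for the perverse $t$-structure \cite[\S10.3]{KS}. Hence the cohomology sheaf of $\Kc^{\otimes p}|_W$ in degree $a$ is supported in codimension at least $a$. If $\Kc_f$ has cohomology in a positive degree, then $\Kc_f^{\otimes p}$ has cohomology in some degree $a\geq p$.
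\end{proof}

\subsection{The comparison}

\begin{proposition}\label{prop:compare}
The map $H_i(U,\Vc^{\otimes k})\to H_i(U',\Vc^{\otimes k})$ is an isomorphism for $i<I$. If \textup{(Sm)} holds, it is surjective for $i=I_0$, and for some $k\leq\delta d+2$ it is not injective in that degree.
\end{proposition}

\begin{proof}
Let $\mathsf E$ be the fiber of $\Ch(U,\Kc^{\otimes k})\to\Ch(U',\Kc^{\otimes k})$. We show that $\mathsf E$ has no homology below degree $I$, and none below $I_0$ under (Sm). By the triangle in \eqref{eq:split}, the same then holds for $\Vc^{\otimes k}$. Call a complex \emph{negligible} if it has no homology below $(n-\frac12)\delta d-O(1)$.

\emph{Step 1: inclusion--exclusion.} Let $\Ac$ be the direct image on $W'$ of the constant sheaf on $\{(s,z):s(z)=0\}$, and let $\Fc$ be the fiber of $\QQ\to\Ac$. The complex $\Sym^R\Fc$ equals $\QQ$ on $U'$. It is filtered with graded pieces $(\bigwedge^r\Ac)[-r]$ for $r\leq R$. Diagonals do not contribute to sign components, so $\bigwedge^r\Ac$ is a summand of the compactly supported direct image $\Ac_r$ of $\QQ$ from $\{(s,\bz)\in W'\times\Conf_r:s(\bz)=0\}$.

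At a section with nonempty zero set $Z$, the stalk of $\Sym^R\Fc$ is $(\bigwedge^R\tilde H^*(Z))[-R]$. This is a summand of the stalk of $\Ac_{R+1}[-R]$. The space defining $\Ac_{R+1}$ has real dimension $\dim W'-2R-2$, and the stalks of $\Kc$ lie in degrees at most $n+1$. By the choice of $R$, the part of $\Ch(W',\Sym^R\Fc\otimes\Kc^{\otimes k})$ over $W'\setminus U'$ is negligible.

Let $W^\circ\subset W$ be the complement of the closure of the set of sections with more than $R$ singular points. The stalks of $\Sym^R\Fc$ vanish on $W^\circ\setminus U$. So, up to a negligible term, $\mathsf E$ is an iterated extension of summands of the fibers of
\[ \Ch(W^\circ,\Gc_r)\to\Ch(W',\Gc_r),\qquad\Gc_r=\Ac_r[-r]\otimes\Kc^{\otimes k},\quad r\leq R. \]

\emph{Step 2: strata.} By \eqref{eq:half}, a stratification of $\Conf_r\times Y^k$ filters $\Gc_r$. Since half-spaces contribute nothing, the stratum $\Sigma$ contributes
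\[ R\Gamma_c(\Xi(\Sigma),\QQ)[2N+(n+1)k-r] \]
to $\Ch(W,\Gc_r)$. This has no homology below $\cost(\Sigma)$.

The same description holds for $W'$, where there are no relations and the costs are given by \eqref{eq:local}. Confining a point to a curve adds $2(n-1)$ to the cost. If $E$ is dependent or $\bz$ is not tame, then some bounded curve contains $r_\Gamma$ points of $\bz$ and $a$ other points of $E$, with $a+2r_\Gamma\geq\delta d-O(1)$. The cost for $W'$ is then at least $r_\Gamma+2(n-1)(a+r_\Gamma)-O(1)$. So these strata are negligible for $W'$. Configurations that are not tame contribute nothing over $W^\circ$, and we discard them.

\emph{Step 3: replacing $W^\circ$ by $W$.} We claim that the pairs $(\bz,f)$ with $\bz$ tame and $f\in W_\bz\setminus W^\circ$ contribute negligibly. A set of $f$ of codimension at least $(n+2)R$ is negligible by the trivial bounds on dimensions and stalks. A reduced curve of degree $e$ imposes at least $\sum_{t\leq d}\min(t+1,e)$ conditions on $W$. So by Lemmas \ref{lem:bertini} and \ref{lem:cost}(4), we may assume that the singular set of $f$ is the union of a finite set and a bounded curve $\Gamma'$, possibly empty, and that $\Kc_f$ lies in degrees at most $0$. A family of pairs of dimension $N-e$ then contributes only in degrees at least $2e-r$.

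If $\Gamma'$ is empty, $f$ is a limit of sections with finitely many, but more than $R$, singular points. Then $e>R$ by Lemma \ref{lem:cost}(3). Otherwise let $r'$ points of $\bz$ lie on $\Gamma'$. Since $f$ is singular along $\Gamma'$, we have $e\geq D-r'-O(1)$. Lemma \ref{lem:cost}(3) gives $e\geq r+(n-2)r'-O(1)$. Adding these gives $2e-r\geq D-O(1)$, which proves the claim.

\emph{Step 4: conclusion.} Over a stratum where $E$ is independent, both $W$ and $W'$ surject onto the space of values on $E$, so the Gysin map is a Thom isomorphism. The remaining strata are bounded by Lemma \ref{lem:cost}(1) and (2). This proves the asserted connectivity of $\mathsf E$.

\emph{Step 5: an unstable class.} Assume (Sm), and choose $k$ attaining the minimum $I_0$. The term $r=0$ gives a map from $\mathsf E$ to the fiber of $\Ch(W,\Kc^{\otimes k})\to\Ch(W',\Kc^{\otimes k})$, and this fiber is $R\Gamma_c(\Theta_k^\circ,\QQ)[(n+1)k]$. By the strict inequality in Lemma \ref{lem:cost}(2), the map is an isomorphism on $H_{I_0}$. Choose $w\in H_{I_0}(\mathsf E)$ that pairs nontrivially with a top-dimensional component of $\Theta_k^\circ$.

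The group $H_{I_0}(W,\Xc[n-1]^{\otimes k})$ is a compactly supported cohomology group of the variety defined like $\Theta_k$, but with the $v_l$ allowed to vanish. That variety contains $\Theta_k^\circ$ as an open subset. The image of $w$ in this group pairs nontrivially with the closure of our component, so it is nonzero. Since $\Kc\to\Xc[n-1]$ factors through $\Vc$, the image of $w$ in $H_{I_0}(U,\Vc^{\otimes k})$ is nonzero. It dies in $U'$ by construction.
\end{proof}

\subsection{The stable values}

\begin{lemma}\label{lem:indep}
As a graded representation of $S_k$, the limit $\varinjlim_{W'}H_*(U',\Vc^{\otimes k})$ is the same for all $d$ with $c_n(\Omega_Y\otimes\Lc^d)\neq0$.
\end{lemma}

\begin{proof}
By the splitting in \eqref{eq:split} and induction on $k$, it suffices to treat $\Xc^{\otimes k}$. Let $B\to Y$ be a bundle of manifolds with fiber homotopy equivalent to $S^{2n+1}$, and let $B^\circ$ be an open subbundle with fiber homotopy equivalent to $S^1$. Write $\mathrm{Sec}(B)$ for the space of continuous sections, and put
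\[ h_*(B,B^\circ)=H_*\big(\mathrm{Sec}(B)\times Y^k,\ \{(s,\by):s(y_l)\in B^\circ\text{ for some }l\}\big). \]
By Alexander duality and the density of the $W'$, the limit for $\Xc^{\otimes k}$ is $h_{*+2nk}$ of the pair $(J^1\setminus0,\{s_0\neq0\})$.

A map of pairs that is a fiberwise rational equivalence on both members induces an isomorphism on $h_*$. To see this, use Mayer--Vietoris and the Gysin sequences of the diagonals to reduce to spaces
\[ \{(s,\by)\in\mathrm{Sec}(B)\times\Conf_a:s(y_l)\in B^\circ\text{ for }l\in S\}. \]
Such a space fibers over the space of $\by$ and of the values $s(y_l)$, $l\in S$. The fiber consists of sections with prescribed values at finitely many points. It is connected and nilpotent, and its rational homotopy type depends only on the fiberwise rationalization of $B$ \cite{Moller}. This argument also shows that $h_*$ has finite type.

Let $S(\Lc)$ be the circle bundle of $\Lc$, embedded in some $\RR^p$. To a smooth fiberwise map $\theta\colon S(\Lc)\to B$ attach the pair formed by $B\times\RR^p$ and a fiberwise tubular neighborhood of the graph of $\theta$. Homotopic maps give isomorphic pairs. Split $J^1=\Lc^d\oplus(\Omega_Y\otimes\Lc^d)$ smoothly. Our pair then receives a rational equivalence from the pair of $\theta_d\colon S(\Lc)\to S(\Lc^d)\subset S(J^1)$.

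The Euler class of $J^1$ vanishes for dimension reasons, and odd spheres are rationally Eilenberg--MacLane spaces. So there is a map $S(J^1)\to S^{2n+1}$ of nonzero degree on the fibers. The class of $S(\Lc^d)$ in $S(J^1)$ is $c_n(\Omega_Y\otimes\Lc^d)$ times that of a fiber, so the composite $S(\Lc)\to S^{2n+1}$ has nonzero degree. For two values of $d$, we can make these degrees equal by composing with self-maps of the sphere. By Hopf's theorem the two maps $S(\Lc)\to Y\times S^{2n+1}$ are then homotopic.
\end{proof}

\begin{proposition}\label{prop:small}
There are integers $b_i(\sigma)$ such that \eqref{eq:stable} holds for $|\sigma|\leq Ad$ and $i<I$. They vanish for $|\sigma|>2i$. Under \textup{(Sm)}, the equality \eqref{eq:stable} fails for $i=I_0$ and some $\sigma$.
\end{proposition}

\begin{proof}
The group $H_i(U,\Vc^{\otimes k})$ is dual to $H^i(U,\Vc^{\otimes k})$. As representations of $S_k$, these groups determine the Betti numbers of the Schur functors of $\Vc$, and hence by induction those of the $\Vc_\sigma$. So the first and last assertions follow from Proposition \ref{prop:compare} and Lemma \ref{lem:indep}.

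For the vanishing, fix $i$ and let $k\to\infty$, with $d$ large in terms of $k$. In this paragraph constants may depend on $i$. Bound $H_i(U',\Vc^{\otimes k})$ using the triangle in \eqref{eq:split} and Steps 1 and 2 above, stratifying only by coincidences. Call an index $l$ \emph{paired} if it belongs to a factor $\Kc$ and $y_l$ coincides with exactly one other $y_{l'}$ and with no point of $\bz$. By \eqref{eq:local} and the degrees of $P[n+1]$, a term with $u$ unpaired indices is the homology of a smooth variety, shifted up by at least $r+2u/3$. So the number of such terms that matter is $O(m_u(k))$. Each variety is, up to homotopy, a bundle over a space $\Conf_a$ with $a\leq k+i$. Its fiber is the product of a torus of dimension at most $k$ and one of finitely many varieties. Its $j$th Betti number is therefore $O(k^j)$, by Totaro's spectral sequence for $\Conf_a$ \cite{Totaro}. Thus
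\[ \dim H^i(U,\Vc^{\otimes k})=O\Big(\sum_{u\leq3i/2}k^{i-2u/3}m_u(k)\Big). \]
If $b_i(\sigma)\neq0$ and $k\equiv|\sigma|\bmod2$, the left side is at least $m_{|\sigma|}(k)$ by \eqref{eq:brauer}. Since $m_u(k)/m_{|\sigma|}(k)$ has order $k^{(u-|\sigma|)/2}$, this forces $|\sigma|\leq2i$.
\end{proof}

\section{Large partitions}\label{sec:large}

In this section we put
\[ m=(n+1)D,\qquad q=3(m+D)+D,\qquad k=2q, \]
and we choose $A$ so that $k+2D\leq Ad$. Let $\jmath\colon U\to W$ be the inclusion.

\subsection{Depth}
A constructible complex $\Gc$ on a smooth variety $T$ has \emph{depth $\geq a$} if $\Gc[\dim T]\in{}^pD^{\geq a}$. We use the following facts from \cite[\S\S1.4, 4.1]{BBD}.
\begin{itemize}
\item A complex of depth $\geq a$ lies in degrees $\geq a$, and its costalks at points lie in degrees $\geq a+\dim T$. If $T$ is affine, then $H^i_c(T,\Gc)=0$ for $i<a+\dim T$.
\item Restriction to a locus defined locally by $e$ equations sends ${}^pD^{\geq a}$ to ${}^pD^{\geq a-e}$. In particular, restriction to a smooth subvariety preserves depth $\geq a$.
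\item For a locally closed immersion $\kappa$, the functors $\kappa^!$ and $R\kappa_*$ preserve ${}^pD^{\geq a}$. So does extension by zero from the complement of a divisor.
\end{itemize}

Let $M$ be any local system on $U$. Extend $M[nk]$ by zero from the locus where all $f(y_l)\neq0$ to $Y^k\times U$. Let $\Qc$ be the derived direct image of the result on $Y^k\times W$, and let $\Hc$ be the derived direct image of $\Qc$ on $Y^k$. Since $\Qc$ is conic, $\Hc=\Qc|_{Y^k\times0}$.

Let $\Cc$ be the complex on $U$ obtained from the relative cohomology of the pairs $(Y,X_f)$, shifted by $n$. Its cohomology sheaves are local systems in degrees $\geq0$. The one in degree $0$ contains $\Vc$, and all other composition factors are constant. We have
\[ H^*(Y^k,\Hc)=H^*(Y^k\times W,\Qc)=H^*(U,\Cc^{\otimes k}\otimes M). \]
These constructions make sense for any number of points. They also make sense with $W$ replaced by a vector subbundle $\Wc\subset T\times W$ over a smooth variety $T$.

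\begin{lemma}\label{lem:depth}
Let $\Omega\subset T\times\Conf_p$ be the open set where $\Wc_t$ surjects onto $H^0(2\by,\Lc^d)$, and let $\Wc_0\to\Omega$ be the kernel bundle. Then $\Qc|_{\Wc_0}$ and $\Hc|_\Omega$ have depth $\geq0$.
\end{lemma}

\begin{proof}
We have $\Qc[\dim\Wc]\in{}^pD^{\geq0}$. So the restriction of $\Qc[\dim\Wc-p]$ to the locus $f(y_1)=\dots=f(y_p)=0$ lies in ${}^pD^{\geq0}$. Suppose that at a point of this locus $X_f$ is smooth at some $y_l$. Then $f(y_l)$ can be used as a local coordinate on the $l$th copy of $Y$. In this coordinate $\Qc$ is an external product with an extension by zero, so its stalk vanishes. Over $\Omega$ the restriction is therefore supported on $\Wc_0$, which has dimension $\dim\Wc-p$. This proves the first claim, and restricting to the zero section gives the second.
\end{proof}

\subsection{A Lefschetz theorem for the marked points}
For $\by\in Y^k$, let $\Phi(\by)\subset Y^k$ be the closed set of tuples that differ from $\by$ in at most $m$ places.

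\begin{proposition}\label{prop:lef}
Let $M$ be any local system on $U$.
\begin{enumerate}
\item $H^i(\Conf_k,\Hc)=0$ for $i<0$.
\item If $i<I$ and a class in $H^i(Y^k,\Hc)$ vanishes on some $\Phi(\by)$, then it vanishes on $\Conf_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Sigma\subset\Conf_k$ be an irreducible subvariety, which we may shrink. At a general point $\by$ of $\Sigma$, let $\Gamma$ be a special curve of $2\by$, and put $B=\{l:y_l\in\Gamma\}$. Either $B$ is empty or $|B|\geq d/3$. We may assume that $\Sigma$ projects into a smooth $T\subset Y^B$ of dimension $t\leq|B|+O(1)$. We may also assume that each $J\subset B$ imposes a constant number $h_J$ of conditions along $T$. Let $\Wc_J\to T$ be the bundle of sections vanishing at the $y_l$ with $l\in J$. Since relations are supported on $\Gamma$, the variety $\Sigma$ lies in the open set $\Omega\subset T\times Y^{B^c}$ where the remaining points impose independent $1$-jet conditions on every $\Wc_J$.

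On $Y^B\times U$ the divisors $f(y_l)=0$ have normal crossings. So the extension by zero of $\QQ[n|B|]$ is an iterated extension of the complexes $\QQ_{Z_J}[n|B|-|J|]$, where $Z_J$ is the intersection of the divisors indexed by $J$. The part of $Z_J$ over $T$ is the open subset of $\Wc_J$ where $f\in U$. It is smooth of codimension $n|B|-|J|-t+h_J$ in $Z_J$. So the $!$-restriction of the $J$th complex to $T\times U$ is the constant sheaf on this open set, placed in degree
\begin{equation}\label{eq:gamma}
\gamma_J=n|B|-2t-|J|+2h_J\geq(n-3)|B|+|B\setminus J|+2h_J-O(1).
\end{equation}
The $!$-restriction commutes with direct images. It also commutes with adding the points indexed by $B^c$, because the pair $(Y,X_f)$ is locally trivial over $U$. By Lemma \ref{lem:depth}, the $!$-restriction of $\Hc$ to $\Omega$ has depth $\geq\gamma:=\min_J\gamma_J$.

If $J$ is independent, then $\gamma_J\geq|B|-O(1)$. If $J$ is dependent, then $|B|\geq h_J\geq\delta d-O(1)$ by Lemma \ref{lem:curve}, and so $\gamma_J\geq(n-1)\delta d-O(1)$. Hence
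\begin{equation}\label{eq:dichotomy}
\gamma\geq0\ \text{ always,}\qquad\gamma\geq I\ \text{ if }|B|\geq D.
\end{equation}
We check that this includes the sharp value of $I$ for $\PP^n$. For $n\geq4$, or for independent $J$, we have $\gamma_J\geq|B|-O(1)$. Let $n=3$ and let $J$ be dependent, so that $h_J\geq d+1$. If $\Gamma$ is a line, then $t\leq|B|+4$ and $\gamma_J\geq2d-6=I$. Suppose $\Gamma$ is not a line. If the special curve of $J$ has degree at least $2$, then $h_J\geq2d-O(1)$. If it is a line, then $B$ has at least $d/3$ points off that line, and so $|B\setminus J|+2h_J\geq 2d+d/3$. In both cases $\gamma_J>I$.

Now stratify $\Conf_k$ by such varieties $\kappa\colon\Sigma\to Y^k$. The derived direct image $\Hc'$ of $\Hc|_{\Conf_k}$ on $Y^k$ is an iterated extension of the complexes $\Gc=R\kappa_*\kappa^!\Hc$. By \eqref{eq:dichotomy} each of them lies in degrees $\geq0$, which proves (1). Moreover, $\Omega$ has codimension at most $n|B|$ in $Y^k$. So each $\Gc$ either lies in degrees $\geq I$ or has depth $\geq-nD$.

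Choose a flag of smooth ample sections of $Y$ through $y_l$, ending with a curve. This stratifies $Y\setminus\{y_l\}$ by smooth affine varieties of positive dimension. Taking products stratifies $Y^k\setminus\Phi(\by)$ by smooth affine varieties of dimension greater than $m=(n+1)D$. For either kind of $\Gc$ it follows that $H^i_c(Y^k\setminus\Phi(\by),\Gc)=0$ for $i<I$. So $H^i(Y^k,\Hc')\to H^i(\Phi(\by),\Hc')$ is injective, which proves (2).
\end{proof}

\subsection{Vanishing near singular hypersurfaces}
Now let $M$ come from an algebraic representation of $G$. For $u\in H^i(U,M)$, the class $\rho(u)\in H^i(U,\Vc^{\otimes k}\otimes M)$ maps to $H^i(Y^k,\Hc)$.

\begin{proposition}\label{prop:ghost}
If $i<I$, then $\rho(u)$ vanishes on $\Phi(\by)$ for some $\by$.
\end{proposition}

\begin{proof}
Take $x_1,\dots,x_q$ and $\Pi$ as in Proposition \ref{prop:versal}. Let $\Sph$ be the unit sphere of $\Pi$, and put $\bx=(x_1,x_1,\dots,x_q,x_q)$.

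\emph{Step 1: $\rho(u)$ vanishes on a neighborhood of $\Phi(\bx)\times\Sph$.} For small $\epsilon>0$, each point of $\Sph$ lies in all but at most $D$ of the compact sets $\Sph_j=\{f\in\Sph:|\lambda_j(f)|\geq\epsilon\}$. Choose disjoint balls $\BB_j$ about the $x_j$ such that $\BB_j$ is a Milnor ball for every $f\in\Sph_j$. Let $\Nc_j$ be a small neighborhood of $\Sph_j$ in $W$. On $\Nc_j\cap U$, the group $F_j=H^{n-1}(X_f\cap\BB_j)$ is the cohomology of the Milnor fiber of $g$. By Subsection \ref{ss:g} it is a nondegenerate summand of $\Vc$, and restriction to $\BB_j$ is the orthogonal projection.

For $S\subset\{1,\dots,q\}$ omitting at most $m+D$ elements, put $\Nc_S=\bigcap_{j\in S}\Nc_j$ and
\[ O_S=\{\by\in Y^k:y_{2j-1},y_{2j}\in\BB_j\text{ for }j\in S\}\times\Nc_S. \]
These open sets are closed under intersection, and their union $O$ contains $\Phi(\bx)\times\Sph$. Therefore
\[ R\Gamma(O,\Qc)=\operatorname{holim}_SR\Gamma(\Nc_S\cap U,\Cc_S\otimes M),\qquad\Cc_S=\bigotimes_{j\in S}F_j^{\otimes2}\otimes\bigotimes_{j\notin S}\Cc^{\otimes2}. \]
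Each $\Cc_S$ lies in degrees $\geq0$. Since the truncation $\tau_{\leq0}$ is functorial, the map $R\Gamma(U,M)\to R\Gamma(O,\Qc)$ factors through the diagram of cohomology sheaves in degree $0$. It then factors through the subdiagram formed by the images of $M$, which are the local systems $M_S$ of Lemma \ref{lem:rho}(2). So it factors through $\operatorname{holim}_SR\Gamma(\Nc_S\cap U,M_S)$. As the $\Nc_j$ shrink, the colimit of these complexes is
\begin{equation}\label{eq:holim}
\operatorname{holim}_SR\Gamma\big(\textstyle\bigcap_{j\in S}\Sph_j,\ R\jmath_*M_S\big).
\end{equation}

Let $f\in\bigcap_{j\in S}\Sph_j$. Since $f$ is versal, near $f$ the space $U$ is, up to a ball, the product of the local discriminant complements of the singular points of $X_f$. The factor at $x_j$ acts through a Zariski dense subgroup of the isometry group of $F_j$. Decompose $M_S$ according to which of the $\gf(F_j)$ act nontrivially. All the local monodromy preserves this decomposition. By Lemma \ref{lem:rho}(2), on each summand at least $q-3(m+D)=D$ of the factors have no invariants. By the K\"unneth formula, the stalk of $R\jmath_*M_S$ at $f$ lies in degrees $\geq D$. So \eqref{eq:holim} has no cohomology in degree $i$, and $\rho(u)$ vanishes on $O$ once the $\Nc_j$ are small.

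\emph{Step 2: separating the pairs.} Put $y_{2j-1}=x_j$, and let $y_{2j}$ approach $x_j$ along an arc. The ideal of the flat limit of $2\by$ contains $\prod_j\mathfrak m_{x_j}^4$, so this limit is independent. Hence $2\by$ is independent for $\by$ near $\bx$ on the arc, and $W_\by$ converges to a space containing $\Lambda$. We can therefore choose $\by\in\Conf_k$ and a subspace $\Pi'\subset W_\by$ of dimension $I$ whose unit sphere $\Sph'$ satisfies $\Phi(\by)\times\Sph'\subset O$.

\emph{Step 3: passing from $\Sph'$ to the origin.} Let $\Gc$ be the direct image on $\Pi'$ of the restriction of $\Qc$ to $\Phi(\by)\times\Pi'$. It is conic, and $H^i(\Pi',\Gc)=H^i(\Phi(\by),\Hc)$. The set $\Phi(\by)$ is covered by the closed sets $Y^J\times\{\by_{J^c}\}$ with $|J|\leq m$, and their intersections have the same form. By proper base change, each such set contributes the restriction to $\{\by_{J^c}\}\times\Pi'$ of the complex $\Qc$ formed from the points in $J^c$ and the coefficients $\Cc^{\otimes J}\otimes M$. These coefficients are built from local systems in degrees $\geq0$. So each contribution has depth $\geq0$ by Lemma \ref{lem:depth}, and by Mayer--Vietoris so does $\Gc$.

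The costalk of $\Gc$ at the origin therefore lies in degrees $\geq I$. Thus $H^i(\Pi',\Gc)\to H^i(\Sph',\Gc)$ is injective, and $\rho(u)$ lies in its kernel by Steps 1 and 2.
\end{proof}

\subsection{Proofs of the main results}\label{ss:end}

\begin{proposition}\label{prop:vanish}
If $i<I$ and $|\sigma|>2i$, then $H^i(U,\Vc_\sigma)=0$.
\end{proposition}

\begin{proof}
We use induction on $i$. By Proposition \ref{prop:small} we may assume $|\sigma|>2D+k$. Put $M=\Vc_\sigma$, which we may assume nonzero, and let $\lambda$ be its highest weight.

Suppose first that $|\lambda|<k$, so that $M=\Vc_\lambda\otimes\det$. Apply Proposition \ref{prop:versal} with $k+2D$ points. Each $f\in\Sph$ has the singularity $g$ at $k+D$ or more of them. On each constituent of $M$, all but at most $k$ of the corresponding groups $\mathrm O(F_j)$ act by the determinant. By the K\"unneth formula, $R\jmath_*M|_{\Sph}$ lies in degrees $\geq D$. Since $R\jmath_*M|_\Pi$ is conic of depth $\geq0$, the group $H^i(U,M)$ injects into $H^i(\Sph,R\jmath_*M)=0$.

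Now suppose $|\lambda|\geq k$. Say that a local system has \emph{size $\leq a$} if its composition factors are among the $\Vc_\tau$ with $|\tau|\leq a$. For $|\tau|\leq k$, the constituents of $V_\tau\otimes V_\sigma$ are indexed by partitions of size greater than $2D$. So by induction
\begin{equation}\label{eq:minimal}
H^a(U,L\otimes M)=0\quad\text{for $a<i$ and every $L$ of size $\leq k$.}
\end{equation}

Define $\Cc^{(k)}$ in the same way as $\Cc^{\otimes k}$, but taking the direct image along $\Conf_k$ instead of $Y^k$. Its cohomology sheaves are local systems, and
\[ H^*(\Conf_k,\Hc)=H^*(U,\Cc^{(k)}\otimes M) \]
for every local system $M$. Apply Proposition \ref{prop:lef}(1) to the dual of the lowest nonzero cohomology sheaf of $\Cc^{(k)}$. It shows that $\Cc^{(k)}$ lies in degrees $\geq0$.

The fiber of $\Cc^{\otimes k}\to\Cc^{(k)}$ is built from cohomology with supports in the partial diagonals $Y^a$, $a<k$. Each of these terms is a tensor product of $a$ complexes built from shifts of $H^*(Y)$ and $H^*(X_f)$. So the cohomology sheaves of the fiber have size $\leq k-1$, and those of $\Cc^{(k)}$ have size $\leq k$. Let $L$ be the kernel of the map from $\Vc^{\otimes k}$ to the degree $0$ cohomology sheaf of $\Cc^{(k)}$. It has size $\leq k-1$, so it projects to zero in $\Vc^{[k]}$.

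Let $u\in H^i(U,M)$. By Propositions \ref{prop:ghost} and \ref{prop:lef}(2), the class $\rho(u)$ maps to zero in $H^i(U,\Cc^{(k)}\otimes M)$. By \eqref{eq:minimal}, the map
\[ H^i(U,(\Vc^{\otimes k}/L)\otimes M)\to H^i(U,\Cc^{(k)}\otimes M) \]
is injective. Hence $\rho(u)$ projects to zero in $H^i(U,\Vc^{[k]}\otimes M)$. By Lemma \ref{lem:rho}(1), the map $M\to\Vc^{[k]}\otimes M$ is a split injection. So $u=0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Let $i<I$. Proposition \ref{prop:small} gives \eqref{eq:stable} for $|\sigma|\leq2i$. For $|\sigma|>2i$ both sides vanish, by Propositions \ref{prop:small} and \ref{prop:vanish}. Enlarging $c$ disposes of the finitely many small $d$, and Theorem \ref{thm:A} follows. Under (Sm), Proposition \ref{prop:small} gives $I\leq\iota(d)\leq I_0$ for large $d$. We saw that $I_0\leq(n-1)\delta d+O(1)$, and that $I_0=I$ for $\PP^n$. This proves Theorem \ref{thm:B}.
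\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
After twisting by $\QQ(N)$, the group $H_c^{2N-i}(U,\Vc_\sigma)$ has weights at most $(n-1)|\sigma|-i$. This settles small $d$ after enlarging $c$. If $|\sigma|>2D$, these groups vanish for $i<I$, both for $d$ and for all larger degrees. This settles such $\sigma$.

Now let $k\leq2D$ be arbitrary. On $W$, the complex $\Kc$ underlies a complex of mixed Hodge modules of weights at most $n+1$. The decomposition of $\Ch(U,\Kc^{\otimes k})$ in the proof of Proposition \ref{prop:compare} comes from algebraic stratifications of $W$ and $\Conf_r\times Y^k$, which we may take to be equivariant. The terms removed in Step 3, and the strata with $E$ dependent, have no homology below degree $I$. They therefore have weights at most $(n+1)k-I$.

Over the locus where $E$ is independent, each pattern of coincidences contributes the class of that locus times a Tate class that does not depend on $d$. By the estimate for $W'$ in Step 2, replacing this locus by the whole configuration space changes the result only in weights at most $(n+1)k-I$. By \eqref{eq:local}, the same holds for adding or omitting terms with $r\geq I$. Hence, modulo such weights, the normalized $S_k$-equivariant Hodge Euler characteristic of $\Kc^{\otimes k}$ on $U$ is the same for $d$ and all larger degrees. On $U$ we have $[\Kc]=[\Vc(-1)]$ plus constant classes of weights at most $n$. Taking Schur functors and using induction on $|\sigma|$ gives the claim.
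\end{proof}

\end{document}
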